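# On the mean value of Hooley's Δ_r-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For integers $r\ge2$ and $n\ge1$, Hooley's function $\Delta_r(n)$ is the largest number of factorizations $n=d_1\cdots d_r$ in which $\log d_2,\dots,\log d_r$ lie in prescribed intervals of length 1. We show that its mean value over $n\le x$ has the same order of magnitude as $(\log\log x)^{r-2}$ times that of the Erdős–Hooley function $\Delta_2$. For large $x$, it lies between $(\log\log x)^{r-0.65}$ and $(\log\log x)^{r-0.45}$.

**Keywords:** Hooley's functions, concentration of divisors, ordered factorizations, average order, Poisson process.

**2020 Mathematics Subject Classification:** primary 11N37; secondary 11K65.

## 1. Introduction

Given integers $r\ge2$ and $n\ge1$, write
$$\Delta_r(n):=\max_{u_2,\dots,u_r\in\mathbb R}\big|\{(d_1,\dots,d_r):d_1\cdots d_r=n,\ e^{u_i}<d_i\le e^{u_i+1}\ (2\le i\le r)\}\big|.$$
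Hooley [8] defined these functions and applied their mean values to Waring's problem and to Diophantine approximation. A twisted version of $\Delta_3$ has since been used to count ideals whose norm is a value of a binary cubic form [10]. The function $\Delta_2$ is the Erdős–Hooley Delta-function.

The sum
$$S_r(x):=\sum_{n\le x}\Delta_r(n)$$
was evaluated to within a factor $(\log x)^{o(1)}$ by Hall and Tenenbaum [6]; see also [7; chapters 6 and 7]. With $\log_k$ standing for the $k$th iterate of the logarithm, their upper bound has the shape
$$S_r(x)\ll x\exp\Big\{O\Big(\sqrt{(\log_2x)\log_3x}\Big)\Big\}.\tag{1.1}$$
Much more is known when $r=2$. Koukoulopoulos and Tao [9] replaced the exponential by $(\log_2x)^{11/4}$, and La Bretèche and Tenenbaum [2] lowered the exponent to $5/2$. Ford, Koukoulopoulos and Tao [5] proved that, for every $\varepsilon>0$,
$$S_2(x)\gg x(\log_2x)^{1+\eta-\varepsilon},\tag{1.2}$$
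where $\eta=0.3533\ldots$ is a constant introduced in [4]. For $r\ge3$, we know of no earlier upper bound for $S_r(x)/x$ by a power of $\log_2x$. One difficulty is that the recursion of [9] averages over a single prime, which controls only one of the $r-1$ directions.

We prove such a bound, and determine the exact order of $S_r(x)/S_2(x)$. For the sake of applications we allow a weight. Let $\mathcal M$ be the set of multiplicative functions $\varrho\ge0$ such that $\varrho(p^\nu)\ll1$ and, for some constant $b_\varrho$,
$$\sum_{p\le y}\frac{\varrho(p)}p=\log_2y+b_\varrho+O\Big(\frac1{(\log y)^2}\Big)\qquad(y\ge2).\tag{1.3}$$

**Theorem 1.1.** *Let $r\ge2$ and $\varrho\in\mathcal M$. Then*
$$\sum_{n\le x}\varrho(n)\Delta_r(n)\asymp S_r(x)\asymp(\log_2x)^{r-2}S_2(x)\qquad(x\ge16).$$

The proof also gives explicit exponents. Put
$$\gamma_0:=\frac{\log2}{\log\{(\log4)/(\log4-1)\}}\approx0.54246.$$

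**Theorem 1.2.** *For $r\ge2$ and $\varepsilon>0$, we have*
$$x(\log_2x)^{r-1+\eta-\varepsilon}\ll S_r(x)\ll x(\log_2x)^{r-1+\gamma_0+\varepsilon}\qquad(x\ge16).$$

*Remarks.* (i) The gap between the two exponents is less than $0.19$ for every $r$, once $\varepsilon$ is small. For $r=2$, the upper exponent is smaller than that of [2].

(ii) We do not determine the true exponent for $r=2$. By Theorem 1.1, any estimate for $S_2(x)$ passes to all $S_r(x)$ with the loss of a constant factor only.

A theorem of Nair and Tenenbaum [12] extends the upper bound to polynomial arguments.

**Corollary 1.3.** *Let $r\ge2$ and $\varepsilon>0$, and let $F$ be an irreducible polynomial of $\mathbb Z[X]$ whose values have no common prime factor. For large $x$ and $x^\varepsilon\le y\le x$, we have*
$$\sum_{x<n\le x+y}\Delta_r(|F(n)|)\ll y(\log_2x)^{r-1+\gamma_0+\varepsilon}.$$

Our method identifies the integers that dominate $S_r(x)$. They are described by thresholds $1=y_{r+1}<y_r<\dots<y_2<x$. Between $y_{s+1}$ and $y_s$ they have $s$ times the normal number of prime factors, and nearly all of these primes go into $s$ of the $r$ factors. Each threshold can be placed in about $\log_2x$ ways. We show that the primes below $y_2$ contribute no more than the pigeonhole principle predicts, and that those above $y_2$ contribute an amount whose order does not depend on $r$.

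## 2. Notation

The integer $r$ is fixed. Implied constants may depend on $r$, on $\varrho$, and on the auxiliary parameters $q,\gamma,\varepsilon$. The number $\varepsilon>0$ is arbitrarily small. The letter $c$ denotes a positive constant, independent of $\varepsilon$, which may change from line to line.

Let $A$ be a finite family of positive real numbers, with sum $\Sigma A$. An *$m$-colouring* is a map $\varphi:A\to\{1,\dots,m\}$, and $\sigma_i(\varphi)$ is the sum of the elements of colour $i$. A *window* of width $h$ is a system of conditions $u_i<\sigma_i(\varphi)\le u_i+h$ $(2\le i\le m)$. The width is 1 unless otherwise stated. In that case every $\sigma_i$, including $\sigma_1$, is confined to an interval of the form $]u,u+m]$.

Let $D_m(A;h)$ be the largest number of $m$-colourings in a window of width $h$, and put $D_m(A):=D_m(A;1)$. For squarefree $n$ we have $\Delta_r(n)=D_r(\{\log p:p\mid n\})$. For disjoint families $A,B$,
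$$D_m(A;h)\le D_m(A\cup B;h)\le m^{|B|}D_m(A;h),\tag{2.1}$$
$$D_m(A;Hh)\le\lceil H\rceil^{m-1}D_m(A;h),\tag{2.2}$$
$$D_m(A\cup B;h)\le D_m(A;h)\,D_m(B;h+\Sigma A).\tag{2.3}$$
The last inequality is obtained by choosing the colouring of $B$ first.

For $1\le s\le r$, let $\mathbb P_s$ be the law of a Poisson process $\mathcal A$ on $]1,\infty[$ with intensity $s\,dt/t$. We write $\mathbb E_s$ for the expectation, and $\|\cdot\|_q$ for the $L^q$-norm under the law in use. Here $q\ge1$ is arbitrary but fixed.

The *level* of a point $t$ is $\lceil\log t\rceil$. For integers $0\le a\le b$, put
$$\mathcal A_{a,b}:=\mathcal A\cap\,]e^a,e^b],\qquad\omega(a,b):=|\mathcal A_{a,b}|,\qquad\omega(b):=\omega(0,b),\qquad Z_{a,b}:=e^{-b}\Sigma\mathcal A_{a,b}.$$
We call the numbers $\omega(k)$ the *counts*. The following standard facts are used freely.

- The sets $e^{-a}\mathcal A_{a,b}$ and $\mathcal A_{0,b-a}$ have the same law.
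- We have $\mathbb E_s\prod_{t\in\mathcal A}\{1+g(t)\}=\exp\{s\int g(t)\,dt/t\}$. Hence $\|Z_{a,b}\|_q\ll1$, and $\mathbb P_s(|\omega(k)-sk|>\kappa k)\ll e^{-ck}$ for fixed $\kappa>0$.
- Given the counts, the points can be listed as independent variables $t_1,t_2,\dots$ with levels $k_1\le k_2\le\cdots$, and $t_n$ has density at most $e^{1-k_n}$.
- If $X\ge0$ depends only on $\mathcal A_{0,J}$, then
$$\mathbb E_1(X)=\mathbb E_s(X/w_s),\qquad w_s:=s^{\omega(J)}e^{-(s-1)J}.\tag{2.4}$$

For $2\le s\le r$, put $\lambda_s:=1/\log\{s/(s-1)\}$ and choose irrational numbers $\alpha_s,\beta_s$ with
$$s-1<\alpha_s<\lambda_s<\beta_s<s.$$
We fix $\beta_s$ now. The number $\alpha_s$ will be taken close to $\lambda_s$ in Corollary 4.3. Put $\beta_1:=0$ and $\alpha_{r+1}:=\infty$.

An interval $]a,b]$ of levels, possibly empty, has *type* $[\alpha,\beta]$ if
$$\omega(a,k)\le\beta(k-a),\qquad\omega(k,b)\ge\alpha(b-k)\qquad(a\le k\le b).$$
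The first condition is void when $\beta=\infty$. The interval is *$s$-regular* if it has type $[\beta_s,\alpha_{s+1}]$, and *$s$-critical* if it has type $[\alpha_s,\beta_s]$. Thus the event that $]0,J]$ is $s$-regular is $\mathcal R_s(J):=\mathcal K_s(J)\cap\mathcal H_s(J)$, where
$$\mathcal K_s(J):=\{\omega(k)\le\alpha_{s+1}k\ \ (0\le k\le J)\},\qquad\mathcal H_s(J):=\{\omega(k,J)\ge\beta_s(J-k)\ \ (0\le k\le J)\}.$$
Finally, we set $\mathcal D_r(L):=\mathbb E_1D_r(\mathcal A_{0,L})$.

## 3. Basic lemmas

**Lemma 3.1.** *For $\varrho\in\mathcal M$ and $x\ge16$, we have*
$$\sum_{n\le x}\varrho(n)\Delta_r(n)\asymp\frac x{\log x}\sum_{n\le x}\frac{\varrho(n)\Delta_r(n)}n\asymp x\,\mathcal D_r(\lfloor\log_2x\rfloor).$$

*Proof.* We may assume that $x$ is large. The first step is classical: compare [7; th. 61] and [5]. Let $\tau_r$ be the $r$-fold divisor function, so that $\Delta_r(m)\le\Delta_r(mn)\le\Delta_r(m)\tau_r(n)$ when $(m,n)=1$. Let $H(y)$ be the sum of $\varrho(m)\Delta_r(m)/m$ over squarefree $m$ with no prime factor exceeding $y$.

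From $\log x\le x/n+\sum_{p^\nu\|n}\log p^\nu$ and Chebyshev's estimate, we get
$$\sum_{n\le x}\varrho(n)\Delta_r(n)\ll\frac x{\log x}\sum_{m\le x}\frac{\varrho(m)\Delta_r(m)}m\ll\frac{xH(x)}{\log x},$$
where the last step removes the squarefull part of $m$.

Conversely, let $y=x^c$ with $c$ small. The terms $m>x^{1/3}$ contribute to $H(y)$ at most
$$\frac{3H(y)}{\log x}\sum_{p\le y}\frac{r\varrho(p)\log p}p\le\tfrac12H(y).$$
Moreover $H(x)\le H(y)\prod_{y<p\le x}\{1+r\varrho(p)/p\}\ll H(y)$. Summing over $n=mp$ with $m\le x^{1/3}$ and $x/2m<p\le x/m$, and using (1.3), we obtain $\sum_{n\le x}\varrho(n)\Delta_r(n)\gg xH(x)/\log x$.

Let $\nu$ be the measure with mass $\varrho(p)/p$ at each point $\log p$. Let $X$ be a Poisson process of intensity $\nu$ on $]0,\log x]$, counted with multiplicity. The configurations without multiple points contribute $\asymp H(x)/\log x$ to $\mathbb ED_r(X)$. By (2.1), allowing multiple points multiplies this by at most $\prod_p\{1+O(1/p^2)\}$. Hence $\mathbb ED_r(X)\asymp H(x)/\log x$.

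The non-decreasing map $\psi(t):=\inf\{v:\nu(]0,v])\ge\log t+b_\varrho\}$ sends the measure $dt/t$ on $]e^{-b_\varrho},\infty[$ to $\nu$. By (1.3), we have $|\psi(t)-t|\ll1/t$. So we may write $X=\psi(X_0)$, where $X_0$ has intensity $dt/t$ on $]e^{-b_\varrho},T]$ and $T\asymp\log x$. By (2.2), each of $D_r(X_0)$ and $D_r(\psi(X_0))$ is $\ll\prod_{t\in X_0}(1+C/t)$ times the other, for a suitable constant $C$.

Let $G$ be either of these two functionals of $X_0$, and let $X_1$ be an independent process of intensity $C\,dt/t^2$ on the same interval. Its total intensity is bounded, so (2.1) gives
$$\mathbb E\Big(G(X_0)\prod_{t\in X_0}(1+C/t)\Big)\asymp\mathbb EG(X_0\cup X_1)\le\mathbb EG(X_0)\,\mathbb Er^{|X_1|}\ll\mathbb EG(X_0).$$
Thus $\mathbb ED_r(X)\asymp\mathbb ED_r(X_0)$. By (2.1) again, changing the endpoints of the interval by bounded factors does not alter this order of magnitude. ∎

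A *dissection* $\mathbf I$ of $]0,L]$ is a partition into consecutive intervals
$$I_r,\ I'_r,\ I_{r-1},\ I'_{r-1},\ \dots,\ I_2,\ I'_2,\ I_1,$$
listed from left to right, with integer endpoints and possibly empty. Let $\mathcal E(\mathbf I)$ be the event that every $I_s$ is $s$-regular and every $I'_s$ is $s$-critical.

**Lemma 3.2.** (i) *For given $L$, exactly one of the events $\mathcal E(\mathbf I)$ occurs.*

(ii) *For $1\le s\le r$ and $J\ge0$, we have $\mathbb P_s(\mathcal R_s(J))\gg1$.*

*Proof.* (i) For irrational $\lambda$, the function $\omega(k)-\lambda k$ attains its maximum on $\{0,\dots,L\}$ at a single point $\ell(\lambda)$, which is non-increasing in $\lambda$. This point is characterized by the conditions
$$\omega(\ell,k)\le\lambda(k-\ell)\quad(k\ge\ell),\qquad\omega(k,\ell)\ge\lambda(\ell-k)\quad(k\le\ell).$$
Since $\beta_r>\alpha_r>\dots>\beta_2>\alpha_2$, the event $\mathcal E(\mathbf I)$ holds precisely when the division points are $\ell(\beta_r),\ell(\alpha_r),\dots,\ell(\beta_2),\ell(\alpha_2)$.

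(ii) Recall that $\beta_s<s<\alpha_{s+1}$. Condition on each of the first $M$ and last $M$ levels containing exactly $s$ points. For fixed $M$, this has probability $\gg1$. The required inequalities involving at most $M$ levels then hold, and one involving $k>M$ levels fails with probability $\ll e^{-ck}$. For large $M$, these probabilities sum to at most $1/2$. ∎

## 4. A moment inequality

This section provides bounds that are accurate to within a factor $e^{\varepsilon J}$ on an interval of $J$ levels. We expand a moment and sort the resulting integral linear forms along a chain of subspaces. Arguments of this kind are used for $\Delta_2$ in [4] and [3].

Let $1\le f\le m\le r$, $0\le a\le J$ and $A:=\mathcal A_{a,J}$. List the points of $A$ as $t_1,\dots,t_N$, with levels $k_1\le\dots\le k_N$. For a set $\Phi\subset\{1,\dots,m\}^N$ of colourings, put
$$D(\Phi):=\max_{u}\big|\{\varphi\in\Phi:u_i<\sigma_i(\varphi)\le u_i+1\ (f<i\le m)\}\big|.$$
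Thus the first $f$ colours are unconstrained.

A *template* consists of the following data:

- a set $P\subset\{1,\dots,N\}$ with $|P|\le m-f$, for which we put $d_n:=f+|\{n'\in P:n'>n\}|$;
- sets of colours $C_d$ $(f\le d\le m)$, with $|C_d|=d$ and $C_f=\{1,\dots,f\}$;
- sets of colours $B_n$ $(1\le n\le N)$, with $|B_n|\le d_n$, and $B_n=C_{d_n}$ whenever $|B_n|=d_n\ge2$.

Its *box* is $B_1\times\dots\times B_N$, and its *weight* is $\prod_{n\le N}|B_n|\prod_{n\in P}e^{-k_n}$.

**Lemma 4.1.** *Let $\Phi$ and $T>0$ be determined by the counts. Assume that every template whose box meets $\Phi$ has weight at most $T$. Then $\|D(\Phi)/T\|_q\ll e^{\varepsilon J}$ under each $\mathbb P_s$.*

*Proof.* Condition on the counts, and fix an integer $h\ge q$. Put $\mathbf v_1=\dots=\mathbf v_f=0$, and let $\mathbf v_{f+1},\dots,\mathbf v_m$ be the canonical basis of $\mathbb R^{m-f}$. To $\varphi_0,\dots,\varphi_j\in\Phi$ we attach the integer matrix $M_j$ whose $n$th column is
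$$\big(\mathbf v_{\varphi_1(n)}-\mathbf v_{\varphi_0(n)},\ \dots,\ \mathbf v_{\varphi_j(n)}-\mathbf v_{\varphi_0(n)}\big).$$
Let $\Pi_j$ be the set of $n$ for which this column is not in the span of the columns of higher index. Then $\varnothing=\Pi_0\subset\Pi_1\subset\cdots$.

The quantity $D(\Phi)^{h+1}$ is at most the number of tuples $(\varphi_0,\dots,\varphi_h)$ such that all coordinates of $M_h(t_1,\dots,t_N)^{\mathsf T}$ lie in $[-1,1]$. The columns indexed by $\Pi_h$ are independent, so they have a maximal minor that is a non-zero integer. Once the other points are fixed, the condition confines $(t_n)_{n\in\Pi_h}$ to a set of volume at most $2^{|\Pi_h|}$. Hence
$$\mathbb E\big(D(\Phi)^{h+1}\,\big|\,\text{counts}\big)\ll_h\sum_{\varphi_0,\dots,\varphi_h\in\Phi}\ \prod_{n\in\Pi_h}e^{-k_n}.\tag{4.1}$$

Fix $\varphi_0,\dots,\varphi_{j-1}$. Classify $\varphi_j$ according to the set $P:=\Pi_j\smallsetminus\Pi_{j-1}$ and the values of $\varphi_j$ on $\Pi_j$. As $|P|\le m-f$, there are $\ll_h(N+1)^m$ classes. We claim that each class lies in the box of a template with this set $P$.

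For $n\in\Pi_j$, take $B_n=\{\varphi_j(n)\}$. Now let $n\notin\Pi_j$. The span $U_n$ of the columns of $M_j$ of index $>n$ is generated by columns indexed by $\Pi_j$, so it depends only on the class. The space
$$U'_n:=\{\mathbf v\in\mathbb R^{m-f}:(0,\dots,0,\mathbf v)\in U_n\}$$
has dimension $d_n-f$. These spaces are nested, so $U'_n$ depends on $n$ only through $d_n$. Since the $n$th column lies in $U_n$, the vector $\mathbf v_{\varphi_j(n)}$ lies in a prescribed coset of $U'_n$.

Partition the colours $i$ according to the coset of $U'_n$ containing $\mathbf v_i$, and let $B_n$ be the block of the prescribed coset. As $\mathbf v_f,\dots,\mathbf v_m$ are affinely independent, the blocks $B$ satisfy
$$\sum_B(|B|-1)\le f-1+\dim U'_n=d_n-1.$$
So $|B_n|\le d_n$, and a block of size $d_n\ge2$ is unique if it exists. When $d_n=f\ge2$, that block is $\{1,\dots,f\}$. This proves the claim.

Therefore $\sum_{\varphi_j}\prod_{n\in\Pi_j\smallsetminus\Pi_{j-1}}e^{-k_n}\ll_h(N+1)^mT$. Summing (4.1) over $\varphi_h,\dots,\varphi_0$ in turn, and using $D(\Phi)^h\le D(\Phi)^{h+1}$, we find
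$$\mathbb E\big(\{D(\Phi)/T\}^h\,\big|\,\text{counts}\big)\ll_hm^N(N+1)^{mh}.$$
Hölder's inequality now gives
$$\|D(\Phi)/T\|_q^q\ll_h\mathbb E_s\big(m^{qN/h}(N+1)^{mq}\big)\ll_h(J+1)^{mq}e^{s(m^{q/h}-1)J}.$$
It remains to take $h$ large. ∎

Let $N(k)$ be the number of points of $A$ of level at most $k$, and put
$$T_m(A):=\prod_{2\le b\le m}\ \max_{0\le k\le J}e^{N(k)/\lambda_b-k}.$$
For $E\ge0$, define $D_{r,s}^E(J)$ like $D_r(\mathcal A_{0,J})$, but counting only the colourings in which every set of $s$ colours leaves out at least $E$ points. Also put
$$W_s^E(J):=\max_u\sum_{\substack{B\subset\mathcal A_{0,J},\ |B|\ge E\\ u<\Sigma B\le u+1}}s^{-|B|}.$$

**Proposition 4.2.** *The following bounds hold under $\mathbb P_s$.*

(i) *For $1\le s\le r$, we have $\|D_m(A)/T_m(A)\|_q\ll e^{\varepsilon J}$.*

(ii) *For $2\le s\le r$, we have $\|\mathbf 1_{\mathcal R_s(J)}D^E_{r,s}(J)/w_s\|_q\ll e^{\varepsilon J-cE}$.*

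(iii) *For $2\le s<r$, we have $\|\mathbf 1_{\mathcal K_s(J)}W_s^E(J)\|_q\ll e^{\varepsilon J-cE}$.*

*Proof.* Consider a template. For $f<b\le m$, let $n_b$ be the number of $n$ with $d_n\ge b$. Let $\kappa_b$ be the level $k_n$ attached to the $(b-f)$th largest element $n$ of $P$, with $\kappa_b:=0$ if there is no such element. Then $n_b\le N(\kappa_b)$, and the weight equals
$$f^N\prod_{f<b\le m}e^{n_b/\lambda_b-\kappa_b}\prod_{n\le N}\frac{|B_n|}{d_n}.\tag{4.2}$$
With $f=1$, this is at most $T_m(A)$. So (i) follows from Lemma 4.1.

For (ii), take $a=0$ and $(f,m)=(1,r)$. For (iii), take $a=0$ and $(f,m)=(s,s+1)$, so that $s^NW_s^E(J)$ has the form $D(\Phi)$. In both cases we let $\Phi$ be empty outside the stated event.

If $b>s$, the condition $\mathcal K_s(J)$ gives $n_b\le\alpha_{s+1}\kappa_b$. Since $\lambda_b>\alpha_{s+1}$, we get
$$n_b/\lambda_b-\kappa_b\le-cn_b.$$
If $f<b\le s$, which happens only in (ii), the condition $\mathcal H_s(J)$ gives $N-n_b\ge\beta_s(J-\kappa_b)$. Since $\lambda_b<\beta_s$, we get
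$$n_b/\lambda_b-\kappa_b\le N/\lambda_b-J-c(N-n_b).$$
Thus (4.2) is at most $s^Ne^{-(s-f)J-cE'}$, where $E'$ is the number of $n$ for which the relation $|B_n|=d_n=s$ fails. A colouring in the box takes its values in $C_s$ at all other points. So $E'\ge E$ if the box meets $\Phi$, and Lemma 4.1 applies. ∎

**Corollary 4.3.** *Let $2\le s\le r$, and let $\mathcal C$ be the event that $]0,J]$ is $s$-critical. If $\alpha_s$ is close enough to $\lambda_s$, then under $\mathbb P_s$ we have*
$$\|\mathbf 1_{\mathcal C}D_r(\mathcal A_{0,J})/w_s\|_4\ll e^{-cJ}.$$

*Proof.* On $\mathcal C$, the maximum of $\omega(k)/\lambda_b-k$ is attained at $k=0$ if $b>s$, and at $k=J$ if $b<s$. For $b=s$, it exceeds the value at $k=J$ by at most $(1-\alpha_s/\lambda_s)J$. Hence $T_r(\mathcal A_{0,J})\le w_se^{(1-\alpha_s/\lambda_s)J}$.

On the other hand, $\mathbb P_s(\mathcal C)\le\mathbb P_s(\omega(J)\le\beta_sJ)\le e^{-c_1J}$, where $c_1>0$ does not depend on $\alpha_s$. The result follows from Proposition 4.2(i) and Hölder's inequality, provided $1-\alpha_s/\lambda_s<c_1/8$. ∎

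The numbers $\alpha_s$ are fixed from now on.

## 5. Bounding the contribution of regular intervals

We now remove the factor $e^{\varepsilon J}$ for regular intervals. Throughout this section $2\le s\le r$, and we work under $\mathbb P_s$.

We first treat $s$ colours. A measure that is bounded to within $e^{\varepsilon J}$ is convolved with one whose Fourier transform decays like a power. Shmerkin [13] used this principle for Bernoulli convolutions. Put $Q(A):=D_s(A)/s^{|A|}$.

**Proposition 5.1.** *There is a constant $\xi\in\,]0,\frac12]$, independent of $q$ and $s$, such that*
$$\|\mathbf 1_{\mathcal H_s(J)}Q(\mathcal A_{a,J})\|_q\ll e^{-(s-1)J}\qquad(0\le a\le\xi J).$$

*Proof.* Choose $\theta>0$ with $(1-2\theta)\beta_s>\lambda_s$ for all $2\le s\le r$, and put $\xi:=\theta^2/2$. We write $|\cdot|_p$ for the norm of $L^p(\mathbb R^{s-1})$.

Let $\mu_A$ be the law of $(\sigma_2,\dots,\sigma_s)$ for a uniformly chosen $s$-colouring of $A$. Thus $\mu_{A\cup B}=\mu_A*\mu_B$ for disjoint $A,B$. Put $\mu:=\mu_{\mathcal A_{a,J}}$. Let $\chi_i$ be the uniform probability density on $[0,e^i[^{s-1}$, and set $K_i:=\chi_{-1}*\chi_0*\dots*\chi_i$.

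Since $K_0=1$ on $[1/e,1]^{s-1}$, we have $Q(\mathcal A_{a,J})\ll|K_0*\mu|_\infty$. Also $|K_i*\mu|_\infty\le e^{-(s-1)i}$ for all $i\ge0$. It therefore suffices to show that, for $0\le i<J$ and $j:=J-i$,
$$\big\|\mathbf 1_{\mathcal H_s(J)}\,|(K_i-K_{i+1})*\mu|_\infty\big\|_q\ll e^{-(s-1)J-cj}.\tag{5.1}$$

This is trivial for bounded $j$. For large $j$, put $k:=\lfloor\theta j\rfloor$ and $h:=\lfloor\theta k\rfloor$. Then $h\ge\xi j$, so $i+h\ge a$. Rescale the process by $e^{-i}$, and in the rescaled process put
$$A_1:=\mathcal A_{h,2h},\qquad A_2:=\mathcal A_{2h,k},\qquad A_3:=\mathcal A_{k,j}.$$
Convolution with a probability measure does not increase norms, so the remaining points may be discarded. Writing $\delta_0$ for the Dirac mass at the origin, we obtain
$$|(K_i-K_{i+1})*\mu|_\infty\ll e^{-(s-1)i}\,|g|_1\,Q(A_3),\qquad g:=(\delta_0-\chi_1)*\chi_0*\mu_{A_1}*\mu_{A_2}.\tag{5.2}$$

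If $N'(l)$ is the number of points of $A$ of level $>l$, the definition of $T_s$ gives
$$T_s(A)/s^{|A|}\le\max_le^{-(s-1)\{l+N'(l)/\lambda_s\}}.\tag{5.3}$$
On $\mathcal H_s(J)$, the set $A_3$ satisfies $N'(l)\ge(1-\theta)\beta_s(j-l)\ge\lambda_s(j-l)$ for $0\le l\le j$. By Proposition 4.2(i),
$$\|\mathbf 1_{\mathcal H_s(J)}Q(A_3)\|_{2q}\ll e^{\varepsilon j-(s-1)j}.\tag{5.4}$$

We turn to $g$. For the set $A_2$, the Poisson variable $N'(l)$ has mean at least $(1-2\theta)s(k-l)$, and $(1-2\theta)s>\lambda_s$. Hence the event
$$\mathcal G:=\{N'(l)\ge\lambda_s(k-l-h/s^2)\ \ (0\le l\le k)\}$$
has probability $1-O(e^{-ch})$. By (5.3) and Proposition 4.2(i),
$$\mathbb E_s\big(\mathbf 1_{\mathcal G}|\chi_0*\mu_{A_2}|_2^2\big)\le\mathbb E_s\big(\mathbf 1_{\mathcal G}Q(A_2)\big)\ll e^{\varepsilon k+h/s-(s-1)k}.$$

Let $\mathbf y\in\mathbb R^{s-1}$ have a coordinate $y$ with $|y|\ge e^{-h}$. Since $|\widehat\mu_{\{t\}}(\mathbf y)|^2\le1-2(1-\cos yt)/s^2$, we have
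$$\mathbb E_s|\widehat\mu_{A_1}(\mathbf y)|^2\le\exp\Big\{-\frac2s\int_{e^h}^{e^{2h}}(1-\cos yt)\frac{dt}t\Big\}\ll e^{-2h/s}.$$
For all other $\mathbf y$, we have $|1-\widehat\chi_1(\mathbf y)|^2\ll e^{-2h}$. As $A_1$ and $A_2$ are independent, Plancherel's formula yields
$$\mathbb E_s(\mathbf 1_{\mathcal G}|g|_2^2)\ll e^{\varepsilon k-h/s-(s-1)k}.$$

The function $g$ is supported in a cube of side $\ll(1+Z_{0,k})e^k$, and $|g|_1\le2$. By the Cauchy–Schwarz inequality, $\mathbb E_s|g|_1\ll e^{-cj}$. Hence $\big\||g|_1\big\|_{2q}\ll e^{-cj}$. Together with (5.2) and (5.4), this proves (5.1). ∎

We next deal with the remaining $r-s$ colours. Fix $\delta\in\,]0,1[$ such that $2\delta\log(1/\delta)+3r\delta\le\xi/2$. Call a subset of $\mathcal A_{a,a+J}$ *sparse* if it has at most $\delta J$ elements. There are at most $\delta^{-\delta J}(1+\delta)^{\omega(a,a+J)}$ such sets. Therefore
$$\mathbb E_s(\text{number of pairs of sparse subsets})\le e^{\xi J/2}.\tag{5.5}$$

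Let $\mathcal U_J$ be the event that any two sparse subsets of $\mathcal A_{0,J}$ whose sums differ by at most $r$ coincide above level $\lfloor\xi J\rfloor$. Given the counts, a pair that differs above this level has such sums with probability $\ll e^{-\xi J}$. Thus
$$1-\mathbb P_s(\mathcal U_J)\ll e^{-\xi J/2}.\tag{5.6}$$

**Lemma 5.2.** *For $2\le s<r$ and $J\ge0$, we have $x_J:=\|\mathbf 1_{\mathcal K_s(J)}W_s^0(J)\|_q\ll1$.*

*Proof.* On $\mathcal U_J$, the sparse sets with sum in a given unit interval all have the same part above level $\lfloor\xi J\rfloor$. Hence
$$W_s^0(J)\le W_s^0(\lfloor\xi J\rfloor)+W_s^{\delta J}(J).$$
We bound the last term by Proposition 4.2(iii). Outside $\mathcal U_J$, we use the same proposition with $E=0$, together with (5.6) and Hölder's inequality. This gives $x_J\le x_{\lfloor\xi J\rfloor}+O(e^{-cJ})$. Since $x_0=1$, the result follows by iteration. ∎

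A colouring of the points of an $s$-regular interval is *concentrated on $C$*, where $C$ is a set of $s$ colours, if the points with colour outside $C$ form a sparse set. The colourings that are not concentrated on any $C$ are counted by $D^{\delta J}_{r,s}(J)$.

**Proposition 5.3.** *For $2\le s\le r$ and $J\ge0$, we have*
$$\|\mathbf 1_{\mathcal R_s(J)}D_r(\mathcal A_{0,J})/w_s\|_q\ll1,\qquad\|\mathbf 1_{\mathcal R_s(J)}D_{r,s}^{\delta J}(J)/w_s\|_q\ll e^{-cJ}.$$

*Proof.* The second bound is a case of Proposition 4.2(ii). For $s=r$, the first is Proposition 5.1 with $a=0$. Let $s<r$. By (5.6) and Proposition 4.2(ii) with $E=0$, we may assume that $\mathcal U_J$ holds. It then suffices to count the colourings in a window that are concentrated on a given set $C$.

Put $a:=\lfloor\xi J\rfloor$. For each $i\notin C$, the points of $\mathcal A_{a,J}$ of colour $i$ are the same in all these colourings. Consequently the set $B_i$ of points of $\mathcal A_{0,a}$ of colour $i$ has its sum in a fixed interval of length $r$.

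Once the $B_i$ are chosen, the rest of $\mathcal A_{0,a}$ can be coloured in $s^{\omega(a)-\sum|B_i|}$ ways. By (2.1), the rest of $\mathcal A_{a,J}$ can then be coloured in at most $D_s(\mathcal A_{a,J};r)$ ways. The total is
$$\ll s^{\omega(J)}\,W_s^0(a)^{r-s}\,Q(\mathcal A_{a,J}).$$
We conclude by Hölder's inequality, Lemma 5.2 and Proposition 5.1. ∎

## 6. Bounding the contribution of the last interval

Here we work under $\mathbb P_1$. As in the study of the normal order of $\Delta_2$ in [11] and [1], we insert the points one at a time. We follow the level sets of the counting function rather than its moments.

For $1\le j\le J$, let $\Gamma(j,J)$ be the maximum over $u$ of the number of sets $B\subset\mathcal A_{j,J}$ such that
$$u<\Sigma B+\Sigma B'\le u+j^{10}\qquad\text{for some }B'\subset\mathcal A_{0,j}.$$

**Lemma 6.1.** *Let $\gamma_0<\gamma<1$. There is a constant $C\ge1$ such that*
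$$\mathbb P_1\big(\Gamma(j,J)>C(J/j)^\gamma\big)\ll e^{-cj}\qquad(1\le j\le J).$$

*Proof.* We may assume that $j$ is large. Put $\vartheta:=1/\gamma$. By the definition of $\gamma_0$, there is a $\kappa\in\,]0,\frac1{10}[$ with
$$2^{\vartheta-1}(\log4-1+4\kappa)\le\log2.\tag{6.1}$$
With probability $1-O(e^{-cj})$, we have $n_0:=\omega(j)\ge j/2$ and $\omega(k)\le(1+\kappa)k$ for all $k\ge j$. Condition on such counts. For $n>n_0$, the point $t_n$ then has density at most $e^{1-(1-\kappa)n}$.

Let $G_{n_0}$ be the indicator function of the set of $u$ for which $]u,u+j^{10}]$ contains a subset sum of $\mathcal A_{0,j}$. For $n>n_0$, put
$$G_n(u):=G_{n-1}(u)+G_{n-1}(u-t_n).$$
Then $\Gamma(j,J)=\max G_{\omega(J)}$. Let $N_h(n)$ be the least number of closed unit intervals covering $\{G_n\ge h\}$. With $\mu:=\log2+\kappa$ and $K:=\kappa n_0/2$, we shall prove inductively that
$$N_h(n)\le e^{\mu n-Kh^\vartheta}\qquad(h\ge1).\tag{6.2}$$
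This holds for $n=n_0$, since $N_1(n_0)\le j^{10}2^{n_0}$ and $N_h(n_0)=0$ for $h\ge2$.

Assume (6.2) for $n-1$, and choose optimal coverings depending only on $t_1,\dots,t_{n-1}$. For $a,b\ge1$, count the pairs $(I,I')$ from the coverings of $\{G_{n-1}\ge a\}$ and $\{G_{n-1}\ge b\}$ such that $I$ meets $I'+t_n$. Let $X_h$ be the sum of these numbers over $a+b=h$. Then
$$N_h(n)\le2N_h(n-1)+X_h.$$

By (6.2), only $a,b\le n$ can contribute. Since $a^\vartheta+b^\vartheta\ge2^{1-\vartheta}h^\vartheta$, the mean of $X_h$ with respect to $t_n$ is
$$\ll n\exp\{(\log4-1+3\kappa)n-2^{1-\vartheta}Kh^\vartheta\}.$$
So, outside an event of conditional probability $\ll n^2e^{-\kappa n}$, we have for all $h$
$$X_h\le\exp\{(\log4-1+4\kappa)n-2^{1-\vartheta}Kh^\vartheta\}.$$
Now $X_h$ is a non-negative integer, so (6.1) gives
$$X_h\le X_h^{2^{\vartheta-1}}\le2^ne^{-Kh^\vartheta}.$$
Hence $N_h(n)\le(e^{-\kappa}+e^{-\kappa n})e^{\mu n-Kh^\vartheta}$, which implies (6.2).

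Thus (6.2) holds for all $n\ge n_0$ with probability $1-O(e^{-cj})$. It yields $\max G_n\le(\mu n/K)^\gamma$, and we take $n=\omega(J)\le2J$. ∎

Put $V_J:=\mathbf 1_{\mathcal R_1(J)}D_2(\mathcal A_{0,J})$ and $\mathcal T(J):=\mathbb E_1V_J$. The choice of $\alpha_2$ in Corollary 4.3 can be made independently of $r$, so $\mathcal T$ does not depend on $r$.

**Proposition 6.2.** (i) *For $\gamma>\gamma_0$, we have $\|V_J\|_q\ll(J+1)^\gamma$.*

(ii) *We have $1\ll\mathcal T(j)\ll\mathcal T(J)$ for $0\le j\le J$, and $\mathcal T(J)\ll\mathcal T(j)$ for $j\le J\le2j$.*

*Proof.* Choosing first the points of level $>j$, we see that
$$V_J\le V_j\,\Gamma(j,J)\qquad(1\le j\le J).\tag{6.3}$$

(i) We may assume $\gamma<1$ and $J\ge1$. On $\mathcal R_1(j)$ we have $T_2(\mathcal A_{0,j})=1$, so $\|V_j\|_{2q}\ll e^{\varepsilon j}$. Let $j^*$ be the least $j\ge1$ with $\Gamma(j,J)\le C(J/j)^\gamma$. It exists since $\Gamma(J,J)=1$. Lemma 6.1 gives $\mathbb P_1(j^*=j)\ll e^{-cj}$, and so
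$$\|V_J\|_q\ll J^\gamma\sum_{j\ge1}\|V_j\mathbf 1_{j^*=j}\|_q\ll J^\gamma.$$

(ii) If $]0,j]$ and $]j,J]$ are 1-regular, so is $]0,J]$. By independence, (2.1) and Lemma 3.2(ii), we get $\mathcal T(J)\gg\mathcal T(j)\gg\mathcal T(0)=1$. For $J\le2j$, relation (6.3) and Lemma 6.1 give $\mathcal T(J)\ll\mathcal T(j)+e^{-cj}\|V_J\|_2\ll\mathcal T(j)$. ∎

## 7. Proof of Theorem 1.1

By Lemma 3.1, applied for $r$ and for 2, it suffices to show that, for large $L$,
$$\mathcal D_r(L)\asymp L^{r-1}\mathcal T(L).\tag{7.1}$$

Given a dissection $\mathbf I$, put
$$J_s:=|I_s|,\qquad J':=\sum_{2\le s\le r}|I'_s|,\qquad\ell:=L-J_1,\qquad A^-:=\mathcal A_{0,\ell},\qquad A^+:=\mathcal A_{\ell,L}.$$
Let $\mathbb P_{\mathbf I}$ be the Poisson law with intensity $s\,dt/t$ on the levels in $I_s\cup I'_s$ $(2\le s\le r)$, and $dt/t$ on all levels $>\ell$.

When $I=\,]a,b]$ is $I_s$ or $I'_s$ with $s\ge2$, put $w_I:=s^{\omega(a,b)}e^{-(s-1)(b-a)}$ and $Z_I:=Z_{a,b}$. Products over $I$ run through these intervals, and $w:=\prod_Iw_I$. By Lemma 3.2(i) and (2.4),
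$$\mathcal D_r(L)=\sum_{\mathbf I}\mathbb E_{\mathbf I}(X_{\mathbf I}),\qquad X_{\mathbf I}:=\mathbf 1_{\mathcal E(\mathbf I)}D_r(\mathcal A_{0,L})/w.\tag{7.2}$$
Let $V$ equal $D_2(A^+;e^\ell)$ if $I_1$ is 1-regular, and 0 otherwise. It is independent of $A^-$ and has the law of $V_{J_1}$.

*The lower bound.* We extend the pigeonhole argument of [5]. There are $\gg L^{r-1}$ dissections with $J'=0$ and $J_1\ge L/2$. Fix one of them. By Lemma 3.2(ii) and Markov's inequality, there is a constant $K$ such that, with probability $\gg1$, each $I_s$ with $s\ge2$ is $s$-regular and satisfies $Z_{I_s}\le K$.

On this event, colour the points with level in $I_s$ arbitrarily with the colours $1,\dots,s$, for each $s\ge2$. Colour $A^+$ with 1 and 2 within an optimal window of width $e^\ell$. Then each $\sigma_s$ with $s\ge2$ lies in an interval of length $\ll e^{J_s+\dots+J_r}$. These colourings are therefore covered by $\ll\prod_{s\ge2}e^{(s-1)J_s}$ windows.

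It follows that $X_{\mathbf I}\gg V$ on this event, and so $\mathbb E_{\mathbf I}(X_{\mathbf I})\gg\mathcal T(J_1)\gg\mathcal T(L)$. This gives the lower bound in (7.1).

*A preliminary upper bound.* Fix any dissection, and put $Z:=\prod_I(2+Z_I)$. For $I=\,]a,b]$, let
$$Y_I:=(2+Z_I)^{2r}D_r(\mathcal A_{a,b};e^a)/w_I$$
if $I$ has its prescribed type, and $Y_I:=0$ otherwise. Put $Y:=\prod_IY_I$. By independence, Corollary 4.3 and Proposition 5.3,
$$\|Y\|_2\ll e^{-cJ'}.\tag{7.3}$$

Assume that $\mathcal E(\mathbf I)$ holds, and consider the colourings of $\mathcal A_{0,L}$ in a given window. By (2.2) and (2.3), each colouring of $A^+$ has at most
$$D_r(A^-)\le Z^{r-1}\prod_{I=\,]a,b]}D_r(\mathcal A_{a,b};e^a)\tag{7.4}$$
extensions in this window. The set of points of $A^+$ with a given colour has its sum in a fixed interval of length $r+\Sigma A^-\ll Ze^\ell$, so it takes $\ll ZV$ values. Any $r-1$ of these sets determine the colouring of $A^+$. Hence $X_{\mathbf I}\ll YV^{r-1}$, and Proposition 6.2(i) gives
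$$\|X_{\mathbf I}\|_2\ll e^{-cJ'}L^r.\tag{7.5}$$

Call a quantity *negligible* if it is $\ll_BL^{-B}$ for every $B$. There are $\ll L^{2r}$ dissections. By (7.5), we may therefore assume $J'\le L^{1/4}$, and we may discard any event of negligible probability. In particular we may assume that
$$\omega(L)\le L^2,\qquad V\le L^{3/5},\tag{7.6}$$
the second condition by Proposition 6.2(i) with $\gamma=0.55$ and $q$ large.

Let $2\le b<r$ with $J_b\ge L^{1/4}$. For colourings whose restriction to $I_b$ is not concentrated, the factor of $I_b$ in (7.4) may be replaced by the rescaled $D_{r,b}^{\delta J_b}(J_b)$. By Proposition 5.3, their contribution is negligible. Splitting the other colourings into $O(1)$ classes, we may assume that the restriction to each such $I_b$ is concentrated on a fixed set $C_b$ of $b$ colours.

*Colours that are sparse on a long interval.* Say that $s\in[2,r-1]$ is *long* if $J_s>L^{1/3}$. Put $M:=48r$. For long $s$, let $b=b(s)\in[2,s]$ maximize $J_b/M^b$. Then
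$$J_b\ge J_s/M^r\ge ML^{1/4},\qquad\sum_{2\le b'<b}J_{b'}\le2J_b/M.\tag{7.7}$$
Going through the long indices in decreasing order, choose distinct colours $i_s\notin C_{b(s)}$. This is possible, since there are at least $r-s$ candidates and at most $r-s-1$ of them are already taken.

We claim that, outside an event of negligible probability, the following holds for every long $s$ and every window:
$$\text{the set }\varphi^{-1}(i_s)\cap A^+\text{ takes }\ll(L/J_s)^{3/5}\text{ values.}\tag{7.8}$$

Write $I_b=\,]a,a']$, $J:=J_b$ and $j:=\lfloor J/M\rfloor$. By (7.7), we have $\ell+j-a'\le4J/M$. Call a subset of $\mathcal A_{a,\ell+j}$ *light* if its intersection with $\mathcal A_{a,a'}$ is sparse. By (5.5), the expected number of pairs of light sets is at most
$$e^{\xi J/2}\,\mathbb E_{\mathbf I}4^{\omega(a',\ell+j)}\le e^{J/4+12rJ/M}=e^{J/2}.$$
Given the counts, two sets that differ above level $\ell$ have sums within $L^3e^a$ of each other with probability $\ll L^3e^{a-\ell}\le L^3e^{-J}$. So we may assume that no pair of light sets does this.

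Take two of our colourings in the same window, and suppose that their points of colour $i_s$ agree above level $\ell+j$. Their points of colour $i_s$ in $\mathcal A_{a,\ell+j}$ form two light sets. By (7.6), the sums of these sets differ by at most $r+L^2e^a\le L^3e^a$. Hence they agree above level $\ell$.

Thus $\varphi^{-1}(i_s)\cap A^+$ is determined by its part above level $\ell+j$. Its sum lies in a fixed interval of length $r+L^2e^\ell\le j^{10}e^\ell$. The number of its values is therefore at most $\Gamma(j,L)$, computed for the process $e^{-\ell}\mathcal A$ restricted to $]1,\infty[$. Since $j\gg J_s>L^{1/3}$, Lemma 6.1 gives (7.8).

*Completion of the proof.* We determine the colouring of $A^+$ by $r-1$ of its colour classes, including all the $i_s$. The remaining classes are one more in number than the indices $s\in[2,r-1]$ that are not long, and each takes $\ll ZV$ values. If $s$ is not long, then (7.6) gives $V\le L^{3/5}\ll\{L/(J_s+1)\}^{9/10}$. Combining this with (7.4) and (7.8), we obtain, apart from terms of negligible expectation,
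$$X_{\mathbf I}\ll YV\prod_{2\le s<r}\Big(\frac L{J_s+1}\Big)^{9/10}.$$
By independence, (7.3) and Proposition 6.2(ii), we have $\mathbb E_{\mathbf I}(YV)\ll e^{-cJ'}\mathcal T(L)$.

A dissection is determined by $J_1,\dots,J_{r-1}$ and the lengths of the $I'_s$. The sum of $e^{-cJ'}$ over the latter lengths is bounded. Hence (7.2) yields
$$\mathcal D_r(L)\ll1+L\,\mathcal T(L)\bigg(\sum_{0\le J\le L}\Big(\frac L{J+1}\Big)^{9/10}\bigg)^{r-2}\ll L^{r-1}\mathcal T(L).$$
This establishes (7.1). ∎

## 8. Proofs of Theorem 1.2 and Corollary 1.3

The upper bound of Theorem 1.2 follows from Lemma 3.1, relation (7.1) and Proposition 6.2(i). The lower bound follows from Theorem 1.1 and (1.2).

For the corollary, let $\varrho(n)$ be the number of roots of $F$ modulo $n$. This function is multiplicative and bounded on prime powers, and it satisfies (1.3) by the prime ideal theorem.

We use the following case of [12; th. 1]. If $G\ge0$ satisfies $G(mn)\le\tau_r(m)G(n)$ whenever $(m,n)=1$, then, under the hypotheses of the corollary,
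$$\sum_{x<n\le x+y}G(|F(n)|)\ll y\prod_{p\le x}\Big(1-\frac{\varrho(p)}p\Big)\sum_{n\le x}\frac{\varrho(n)G(n)}n.$$
Take $G=\Delta_r$. The product is $\ll1/\log x$, so Lemma 3.1 bounds the right-hand side by $\ll yS_r(x)/x$. Theorem 1.2 completes the proof. ∎

## References

[1] R. de la Bretèche & G. Tenenbaum, Two upper bounds for the Erdős–Hooley Delta-function, *Sci. China Math.* **66** (2023), 2683–2692.

[2] R. de la Bretèche & G. Tenenbaum, Note on the mean value of the Erdős–Hooley Delta-function, *Acta Arith.* **219** (2025), 379–394.

[3] R. de la Bretèche & G. Tenenbaum, On moments of the Erdős–Hooley Delta-function, preprint (2025).

[4] K. Ford, B. Green & D. Koukoulopoulos, Equal sums in random sets and the concentration of divisors, *Invent. Math.* **232** (2023), 1027–1160.

[5] K. Ford, D. Koukoulopoulos & T. Tao, A lower bound on the mean value of the Erdős–Hooley Delta function, *Proc. London Math. Soc.* (3) **129** (2024), e12618.

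[6] R.R. Hall & G. Tenenbaum, The average orders of Hooley's $\Delta_r$-functions, II, *Compositio Math.* **60** (1986), 163–186.

[7] R.R. Hall & G. Tenenbaum, *Divisors*, Cambridge Tracts in Mathematics 90, Cambridge University Press (1988).

[8] C. Hooley, On a new technique and its applications to the theory of numbers, *Proc. London Math. Soc.* (3) **38** (1979), 115–151.

[9] D. Koukoulopoulos & T. Tao, An upper bound on the mean value of the Erdős–Hooley Delta function, *Proc. London Math. Soc.* (3) **127** (2023), 1865–1885.

[10] A. Lartaux, Sur le nombre d'idéaux dont la norme est la valeur d'une forme binaire de degré 3, arXiv:2102.06256.

[11] H. Maier & G. Tenenbaum, On the normal concentration of divisors, 2, *Math. Proc. Cambridge Philos. Soc.* **147** (2009), 513–540.

[12] M. Nair & G. Tenenbaum, Short sums of certain arithmetic functions, *Acta Math.* **180** (1998), 119–144.

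[13] P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, *Geom. Funct. Anal.* **24** (2014), 946–958.
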